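\documentclass[11pt, a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\FK}{\operatorname{FK}}
\newcommand{\id}{\mathrm{id}}

\title[Minimal self-joinings in every Kakutani class of zero entropy]{Feldman-Katok matches and minimal self-joinings in every Kakutani class of zero entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

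\begin{document}

\begin{abstract}
We prove that every ergodic automorphism of zero entropy induces, on a set of measure arbitrarily close to one, an automorphism that has minimal self-joinings and countable Lebesgue spectrum. Minimality of self-joinings holds for all orders and all powers. It follows that a Kakutani equivalence class contains a prime automorphism if and only if its entropy is zero.

The induced automorphism is the limit of a sequence of random modifications that is Cauchy for the Feldman-Katok pseudometric of Kwietniak and \L\k{a}cka. Every self-joining of the limit produces order-preserving matches between the columns of each approximating tower. In zero entropy there are so few of these matches that one random choice controls all of them.
\end{abstract}
\maketitle

\section{Introduction}
An \emph{automorphism} is an invertible measure-preserving transformation $T$ of a nonatomic standard probability space $(X,\mu)$. If $T$ is ergodic and $\mu(A)>0$, then the first return map $T_A$ is again an ergodic automorphism, said to be \emph{induced} by $T$. Two ergodic automorphisms are \emph{Kakutani equivalent} if they induce isomorphic automorphisms \cite{Kakutani}. Inducing preserves zero entropy. Feldman \cite{Feldman} discovered that it preserves much more, and there are in fact uncountably many Kakutani classes of zero entropy \cite{ORW}. It is an old problem to decide which properties can nevertheless be reached by inducing from an \emph{arbitrary} automorphism, see \cite[Section 9]{KaLe}.

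Several answers are known. Every ergodic automorphism induces a weakly mixing one (Conze \cite{Conze}), a mixing one (Friedman and Ornstein \cite{FO}), and one whose maximal spectral type is Lebesgue (de la Rue \cite{Rue}). Abdedou, Fayad, and Thouvenot \cite{AFT} answered a question of Ratner by inducing countable Lebesgue spectrum. In positive entropy one can go beyond the spectrum and induce a $K$-automorphism (Ornstein and Smorodinsky \cite{OS}, see also \cite{JR}). In zero entropy the general results just listed are all spectral. They leave open whether inducing can remove the factors, the commuting maps, and the self-joinings of a given automorphism.

The strongest form of this problem asks for \emph{minimal self-joinings}, a property introduced by Rudolph \cite{Rudolph}. A weakly mixing automorphism with this property is prime (it has no nontrivial proper factors) and commutes only with its own powers. The classical examples are Rudolph's map, Chacon's map \cite{JRS}, and the mixing maps of rank one \cite{King}. All of them are loosely Kronecker, that is, they lie in the Kakutani class of irrational rotations. We have not found the problem for a general class formulated in print. To our knowledge it was not known even whether every class of zero entropy contains a prime automorphism.

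We solve this problem. \emph{Every ergodic automorphism of zero entropy induces, on a set of measure arbitrarily close to one, an automorphism with minimal self-joinings and countable Lebesgue spectrum} (Theorem \ref{thm:main}). Self-joinings are minimal in Rudolph's strong sense, which covers any finite number of arbitrary nonzero powers. The induced automorphism is prime and mixing of all orders, and there is a continuum of pairwise disjoint choices for it (Theorem \ref{thm:continuum}). In zero entropy this contains the existence results of \cite{AFT,FO,Rue}. The assumption on entropy is necessary (Corollary \ref{cor:prime}). A Baire category argument cannot give the theorem, because a generic automorphism induced by a loosely Kronecker one is rigid \cite{JR}.

Our construction has a parallel in the work of Kwietniak and \L\k{a}cka \cite{KL}. They compare orbits through order-preserving matches, which leads to the \emph{Feldman-Katok pseudometric}, and they study a limit system through its matches with the terms of a Cauchy sequence. Their approximating systems are periodic, so their limits are loosely Kronecker. We build a Cauchy sequence inside a prescribed Kakutani class. At each step we take a tall tower, cut its columns into blocks, and trim the two ends of each block by random amounts. An orbit of a self-joining of the limit, read through the matches with one such tower, is an order-preserving match between several of its columns. The later steps make this match impossible to predict. However, order preservation keeps the number of possible matches small, and zero entropy does the same for the number of columns. A union bound therefore treats all matches at once, and with them all self-joinings.

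Several other ingredients have classical sources. Random displacement of blocks is Ornstein's device \cite{Ornstein}, and Rudolph \cite{Rudolph} used it to control joinings in a rank one construction. Imitating independent random deletions inside a tall tower is the method of \cite{FO}, and its use for smoothing spectral measures is due to de la Rue \cite{Rue} and was developed in \cite{AFT}. Recognising a product measure by its invariance under a shift of one coordinate is the method of \cite{JRS,Ratner}. Counting order-preserving matches also underlies the continuity of entropy in the $\bar f$ metric \cite{ORW}. What is new here is control of all joinings over an arbitrary base of zero entropy, in a form that survives the later steps.

\subsection*{Organisation of the paper}
Section \ref{sec:basics} fixes the notation and recalls the standard tools. Section \ref{sec:trimming} describes the trimming construction and the properties that we require of each step. In Section \ref{sec:exist} we show that a random trimming has these properties (Theorem \ref{thm:exist}). This is the only place where the construction needs zero entropy. Sections \ref{sec:msj} and \ref{sec:spectrum} are independent of each other. They determine the self-joinings of the limit (Theorem \ref{thm:msj}) and its spectrum (Theorem \ref{thm:lebesgue}). Section \ref{sec:final} collects the conclusions.

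\section{Basic definitions and notation}\label{sec:basics}
We write $\N=\{1,2,\ldots\}$ and denote the indicator function of a set $p$ by $\chi_p$. All sets and maps are measurable, and null sets are ignored.

\subsection{Automorphisms (standing assumptions)}
We assume that $T$ is an ergodic automorphism of $(X,\mu)$ with zero entropy. Up to isomorphism we may take $X=\{0,1\}^\N$, with a compatible metric $\rho$. The map $T$ need not be continuous. Let $\cP_m$ be the partition of $X$ according to the first $m$ coordinates.

\subsection{Induced automorphisms}
If $\mu(B)>0$, then $T_B$ preserves the normalised restriction $\mu_B$ of $\mu$ to $B$. It is ergodic, and by Abramov's formula \cite{Abramov} it has zero entropy. For $A\subset B$ we have $(T_B)_A=T_A$.

\subsection{Joinings}
Let $S$ be an ergodic automorphism of $(A,\nu)$ and let $\bl=(l_1,\ldots,l_k)$ be a tuple of nonzero integers. Put $S_\bl=S^{l_1}\times\dots\times S^{l_k}$. An \emph{$\bl$-joining} is an $S_\bl$-invariant probability measure on $A^k$ all of whose one-dimensional marginals equal $\nu$. A measure on $A^I$ is \emph{off-diagonal} if it is the image of $\nu$ under a map $x\mapsto(S^{d_i}x)_{i\in I}$ with $d_i\in\Z$.

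\begin{defn}[Rudolph \cite{Rudolph}]
The automorphism $S$ has \emph{minimal self-joinings} if for every $k$, every $\bl$, and every ergodic $\bl$-joining $\lambda$ there is a partition of $\{1,\ldots,k\}$ such that $l_i$ is constant on each class and $\lambda$ is a product of off-diagonal measures, one for each class.
\end{defn}

A weakly mixing automorphism with minimal self-joinings is prime and commutes only with its powers, see \cite{Rudolph} or \cite[Chapter 12]{Glasner}. Two automorphisms are \emph{disjoint} if the product measure is their only joining.

\subsection{Spectrum}
The circle $[-\pi,\pi)$ carries the normalised Lebesgue measure, and $\|\cdot\|_1$ denotes the corresponding $L^1$ norm. The \emph{spectral measure} of $f\in L^2(\nu)$ is determined by $\int e^{it\theta}\,d\sigma_f(\theta)=\langle f\circ S^t,f\rangle$ for $t\in\Z$. Let $L^2_0(\nu)$ be the space of functions with integral zero. We say that $S$ has \emph{countable Lebesgue spectrum} if its spectrum on $L^2_0(\nu)$ is absolutely continuous and has infinite multiplicity at Lebesgue almost every point. This implies that $S$ is mixing.

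\subsection{Feldman-Katok pseudometric}
Following \cite{KL}, an \emph{$(n,\delta)$-match} of sequences $(x_j)_{j\ge0}$ and $(z_j)_{j\ge0}$ in $X$ is an increasing bijection $\pi$ between two subsets of $\{0,\ldots,n-1\}$ such that $\rho(x_j,z_{\pi(j)})<\delta$ whenever $\pi(j)$ is defined. The \emph{Feldman-Katok distance} $\FK$ between the sequences is the infimum of those $\delta>0$ for which, for all large $n$, some $(n,\delta)$-match has more than $(1-\delta)n$ elements in its domain.

\begin{fact}\label{fact:FK}
If $A\subset B$ and $\mu(A)>0$, then for almost every $x\in A$ we have
\[
\FK\big((T_B^jx)_{j\ge0},(T_A^jx)_{j\ge0}\big)\le 1-\mu(A)/\mu(B).
\]
\end{fact}
\begin{proof}
The second sequence consists of those terms of the first that lie in $A$. Match each of these terms with itself and apply the ergodic theorem.
\end{proof}

\subsection{Towers}
Let $U=T_B$ and let $\cQ$ be a finite partition of $B$. Write $\cQ(x)$ for the atom containing $x$, and put $\cQ^N=\bigvee_{j=0}^{N-1}U^{-j}\cQ$.

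\begin{fact}\label{fact:tower}
Let $\delta>0$. For every sufficiently large $N$ there are a set $E\subset B$ and a family $\cC$ of atoms of $\cQ^N$ such that
\begin{enumerate}[(i)]
\item the sets $E,UE,\ldots,U^{N-1}E$ are pairwise disjoint, $N\mu_B(E)>1-\delta$, and $E$ is independent of $\cQ^N$ with respect to $\mu_B$;
\item $|\cC|\le e^{\delta N}$ and $\mu_B(\bigcup\cC)>1-\delta$.
\end{enumerate}
\end{fact}
\begin{proof}
Part (i) is the strong form of Rokhlin's lemma \cite{Shields}. For (ii), take the atoms of measure at least $e^{-\delta N}$. By Markov's inequality, the total measure of the other atoms is at most the Shannon entropy of $\cQ^N$ divided by $\delta N$. This tends to zero because $U$ has zero entropy.
\end{proof}

\subsection{Hoeffding's inequality}
If $Y_b$ are finitely many independent real random variables with $|Y_b|\le n_b$, then the probability that $|\sum_b(Y_b-\E Y_b)|\ge z$ is at most $2\exp(-z^2/(2\sum_bn_b^2))$, see \cite{Hoeffding}.

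\section{Trimming construction}\label{sec:trimming}

\subsection{Parameters}
Fix $0<\eps<1/2$. The following numbers depend only on $\eps$, and we choose all of them before the construction starts. Put $R_0=W_0=1$. For $m\ge1$ put
\[
\eta_m=2^{-m},\qquad \eps_m=\frac{\eps\eta_m}{12W_{m-1}},\qquad r_m=500\cdot2^mm^5R_{m-1},\qquad R_m=\Big\lceil\frac{2r_m^2}{\eps_m}\Big\rceil.
\]
Next choose an integer $L_m\ge R_m$ so large that the numbers
\[
W_m=3mL_m,\qquad \beta_m=\frac{\eta_m}{12m^4W_m},\qquad q_m=2\exp\Big(-\frac{\eta_m^2L_m}{8R_m}\Big)
\]
satisfy
\begin{equation}\label{eq:L}
(e/\beta_m)^m\,q_m\le e^{-2}.
\end{equation}
This is possible because $1/\beta_m$ is linear in $L_m$, while $q_m$ decays exponentially. The sequence $(W_m)$ is increasing, and
\begin{equation}\label{eq:growth}
r_m>m,\qquad \frac1{r_m}\le\frac{\eta_m}{6},\qquad R_m\ge r_m^2,\qquad R_{m+1}\ge R_m^2,\qquad r_{m+1}\ge2r_m.
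\end{equation}
When $m$ is fixed we drop it from $\eta,r,R,L,W,\beta,q$, and we write $R'=R_{m+1}$.

\subsection{One step}
Fix $m$, a set $B$ of positive measure, and a finite partition $\cQ$ of $B$ that refines $\cP_m$ on $B$. Let $U=T_B$. A \emph{trimming of order $m$} of $(B,\cQ)$ consists of the following data:
\begin{itemize}
\item an integer $n\ge1$, for which we put $N=n(R+r)$ and $H=nR$;
\item a set $E\subset B$ such that $E,UE,\ldots,U^{N-1}E$ are pairwise disjoint;
\item a nonempty family $\cC$ of atoms of $\cQ^N$, called \emph{columns};
\item numbers $u_{c,b}\in\{0,\ldots,r-1\}$, called \emph{shifts}, for $c\in\cC$ and $0\le b<n$.
\end{itemize}
Above $E\cap c$ we cut the tower into $n$ pieces of height $R+r$. From the $b$th piece we keep $R$ consecutive levels, skipping the first $u_{c,b}$. Thus for $h=bR+i$ with $0\le b<n$ and $0\le i<R$ we put
\[
[c,h]=U^{b(R+r)+u_{c,b}+i}(E\cap c),\qquad\text{and}\qquad B^*=\bigcup_{c\in\cC}\bigcup_{h=0}^{H-1}[c,h].
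\]
We call $(c,h)$ the \emph{address} of the points of $[c,h]$, and $h$ their \emph{height}. The $R$ addresses with the same $c$ and $b$ form a \emph{block}. The map $T_{B^*}$ sends $[c,h]$ onto $[c,h+1]$ for $h<H-1$.

Each set $[c,h]$ lies in one atom of $\cQ$. For a given address, this atom depends on the shifts only through the shift of its own block. The \emph{label} of $x\in[c,bR+i]$ is
\[
\xi(x)=(\cQ(x),u_{c,b},i).
\]

Two addresses are \emph{near} if they have the same column and their heights differ by at most $W$. An address $(c,h)$ is \emph{inner} if $W\le h<H-W$.

\subsection{Tests and matches}
A \emph{test of order $m$} consists of an integer $2\le k\le m$, a tuple $\bl=(l_1,\ldots,l_k)$ with $0<|l_j|\le m$, and sets $p_1,\ldots,p_k\in\cP_1\cup\dots\cup\cP_m$. There are finitely many such tests. Given a test, let $\chi_j(c,h)$ be the constant value of $\chi_{p_j}$ on $[c,h]$. For a tuple $\ba=((c_j,h_j))_{j=1}^k$ of inner addresses define
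\begin{equation}\label{eq:Delta}
\Delta(\ba)=\frac1L\sum_{t=0}^{L-1}\big(\chi_1(c_1,h_1+l_1t+1)-\chi_1(c_1,h_1+l_1t)\big)\prod_{j=2}^k\chi_j(c_j,h_j+l_jt).
\end{equation}
This number measures how much the joint statistics of $k$ pieces of columns change when the first piece is moved by one step.

\begin{defn}
A tuple $\ba$ of $k$ addresses is \emph{bad} for the test if all its addresses are inner, the first of them is near none of the others, and $|\Delta(\ba)|>\eta$.
\end{defn}

\begin{defn}
A sequence $\ba^1,\ldots,\ba^s$ of tuples of $k$ addresses is an \emph{$\bl$-match} of length $s$ if, for each $j$, the $j$th addresses of these tuples have the same column, and their heights increase strictly when $l_j>0$ and decrease strictly when $l_j<0$. The match is \emph{spread} if addresses taken from different tuples are never near.
\end{defn}

For $\bl=(1,1)$ an $\bl$-match is an increasing bijection between subsets of two columns, as in the definition of $\FK$.

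\subsection{Independent model}
Let $x$ have law $\mu_B$. Let $v_0,v_1,\ldots$ be uniformly distributed on $\{0,\ldots,r-1\}$, independent of each other and of $x$. For $h=bR+i$ with $b\ge0$ and $0\le i<R$ put
\begin{equation}\label{eq:model}
y_h=U^{b(R+r)+v_b+i}x,\qquad \zeta_h=(\cQ(y_h),v_b,i).
\end{equation}
A \emph{model law} is a finite convex combination of the laws of the words $\zeta_h\zeta_{h+1}\ldots\zeta_{h+R'}$, where $h\ge0$.

\begin{defn}\label{def:good}
A trimming of order $m$ is \emph{good} if the following conditions hold.
\begin{enumerate}[({G}1)]
\item $\mu(B\setminus B^*)\le\eps_m$.
\item $H\ge6W_{m+1}/\eta_m$ and $\beta H\ge1$.
\item For no test of order $m$ is there a spread $\bl$-match of length $\lceil\beta H\rceil$ all of whose tuples are bad.
\item The law of the word $\xi(x)\xi(T_{B^*}x)\ldots\xi(T_{B^*}^{R'}x)$ under $\mu_{B^*}$ is within $1/(4R')$ of a model law in the $\ell^1$ norm.
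\end{enumerate}
\end{defn}

\subsection{Trimming sequences}
\begin{defn}
Sets $X=A_0\supset A_1\supset\ldots$ form a \emph{trimming sequence} if each $A_m$ with $m\ge1$ is the set $B^*$ of a good trimming of order $m$ of $(A_{m-1},\cQ_m)$. Here $\cQ_1=\cP_1$, and $\cQ_{m+1}$ is the common refinement of $\cP_{m+1}$ and the partition of $A_m$ by addresses. The \emph{limit} of the sequence is $S=T_A$, where $A=\bigcap_mA_m$.
\end{defn}

We write $\nu=\mu_A$. We denote by $a_m(x)$ the address of $x\in A_m$ at step $m$, and by $H_m$ the number $H$ of that step. By construction $a_{m+1}(x)$ determines $a_m(x)$, and $a_m(x)$ determines $\cP_m(x)$. From (G1) we get
\begin{equation}\label{eq:tail}
\mu(A)>1-\eps>\frac12,\qquad \mu(A_m\setminus A)\le\sum_{j>m}\eps_j\le\frac{\eta_m}{24W_m}\quad(m\ge1).
\end{equation}
By Fact \ref{fact:FK}, for almost every $x\in A$ the $T_{A_m}$-orbits of $x$ converge in $\FK$ to its $S$-orbit, and the $m$th distance is at most $\eta_m/(12W_m)$. We will use the matches behind this estimate, in the following form.

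A point $x\in A$ is \emph{$m$-regular} if $a_m(x)=(c,h)$ is inner and $a_m(S^jx)=(c,h+j)$ whenever $|j|\le W_m$. Let $Z_m$ be the set of $x\in A$ such that $T_{A_m}^jx\notin A$ for all $1\le j<H_m-h$, where $h$ is the height of $x$. In other words, $x\in Z_m$ if $x$ is the last point of $A$ in its passage through the column.

\begin{fact}\label{fact:limit}
For every $m\ge1$ the following hold.
\begin{enumerate}[(i)]
\item The set of points of $A$ with a given address $a_m$ has $\nu$-measure at most $2/H_m$.
\item The set of points that are not $m$-regular has $\nu$-measure at most $\eta_m$.
\item $\nu(Z_m)\le2/H_m$. If $x\in A\setminus Z_m$, then $Sx$ has the same column as $x$ and a greater height.
\end{enumerate}
\end{fact}
\begin{proof}
The $H_m$ sets $[c,h]$ with a given $c$ are disjoint and have equal measure. Together with $\mu(A)>1/2$ this gives (i).

If $a_m(x)$ is inner and $T_{A_m}^jx\in A$ for all $|j|\le W_m$, then $S^jx=T^j_{A_m}x$ for these $j$, so $x$ is $m$-regular. By (G2) and \eqref{eq:tail}, the remaining points have $\nu$-measure at most
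\[
2\Big(\frac{2W_m}{H_m}+3W_m\cdot\frac{\eta_m}{24W_m}\Big)\le\frac23\eta_m+\frac14\eta_m.
\]
This proves (ii). Each passage through a column contains at most one point of $Z_m$, so $\mu(Z_m)\le\mu(A_m)/H_m$. The last assertion in (iii) follows from the definition of $Z_m$.
\end{proof}

\section{Random trimmings are good}\label{sec:exist}

We now show that the construction can always be continued.

\begin{thm}\label{thm:exist}
Let $m\ge1$ and $\mu(B)>0$, and let $\cQ$ be a finite partition of $B$ refining $\cP_m$ on $B$. Then $(B,\cQ)$ has a good trimming of order $m$. In particular, trimming sequences exist.
\end{thm}

Put
\[
\delta=\min\Big\{\frac{\eps_m}4,\ \frac{\beta}{2m},\ \frac1{16R'}\Big\}.
\]
For large $n$ take $E$ and $\cC$ from Fact \ref{fact:tower} with $N=n(R+r)$. Choose the shifts $u_{c,b}$ independently and uniformly at random. Probabilities in this section refer to this choice. Before proving the theorem we establish three lemmas.

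The $j$th address of a tuple contributes to \eqref{eq:Delta} only through heights within $mL$ of $h_j$. We say that an address $(c,h)$ \emph{uses} the blocks of $c$ that contain a height within $mL$ of $h$. Since $W\ge2mL+R$, two addresses that are not near use no common block.

\begin{lem}\label{lem:one}
For a fixed test, a fixed tuple $\ba$ is bad with probability at most $q$.
\end{lem}
\begin{proof}
We may assume that all addresses of $\ba$ are inner and that the first is near none of the others. Condition on the shifts of all blocks that are not used by the first address. The products over $j\ge2$ in \eqref{eq:Delta} are then constants equal to $0$ or $1$.

Consider the $L$ terms of the sum $L\Delta(\ba)$. Each has absolute value at most $1$. For at most $mL/R+1$ values of $t$, the height $h_1+l_1t$ is the last height of a block. We set these terms aside.

For any other $t$, the heights $h_1+l_1t$ and $h_1+l_1t+1$ lie in the same block, with some number $b$. Up to a constant factor $0$ or $1$, the term has the form $w(u_{c_1,b}+1)-w(u_{c_1,b})$, where $w$ is a nonrandom function with values in $\{0,1\}$. Its expectation telescopes to $(w(r)-w(0))/r$, which has absolute value at most $1/r$.

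Let $Y_b$ be the sum of these terms for block $b$, and let $n_b$ be their number. The variables $Y_b$ are independent, $|Y_b|\le n_b\le R$, and $\sum_bn_b\le L$. By \eqref{eq:growth},
\[
\Big|L\Delta(\ba)-\sum_b(Y_b-\E Y_b)\Big|\le\frac{mL}R+1+\frac Lr\le\frac{3L}{r}\le\frac{\eta L}2.
\]
So if $\ba$ is bad, then $|\sum_b(Y_b-\E Y_b)|\ge\eta L/2$. As $\sum_bn_b^2\le RL$, Hoeffding's inequality bounds the probability of this event by $2\exp(-\eta^2L/(8R))=q$.
\end{proof}

\begin{lem}\label{lem:matches}
The probability that {\rm(G3)} holds tends to $1$ as $n\to\infty$.
\end{lem}
\begin{proof}
Fix a test and put $s=\lceil\beta H\rceil$. Because a match preserves order, an $\bl$-match of length $s$ is determined by $k$ columns and $k$ sets of $s$ heights. We have $N\le2H$, so $|\cC|^m\le e^{2m\delta H}\le e^s$. Hence the number of $\bl$-matches of length $s$ is at most
\begin{equation}\label{eq:count}
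|\cC|^m\binom Hs^m\le e^s\Big(\frac{eH}s\Big)^{ms}\le e^s\Big(\frac e\beta\Big)^{ms}.
\end{equation}
Different tuples of a spread match use disjoint sets of blocks, so the events that they are bad are independent. By Lemma \ref{lem:one}, all of them are bad with probability at most $q^s$. By \eqref{eq:count} and \eqref{eq:L}, the probability that this happens for some spread match is at most $e^{-s}$. The number of tests does not depend on $n$, and $s\to\infty$.
\end{proof}

\begin{lem}\label{lem:law}
The probability that {\rm(G4)} holds tends to $1$ as $n\to\infty$.
\end{lem}
\begin{proof}
Since $E$ is independent of $\cQ^N$, under $\mu_{B^*}$ the address $(c,h)$ has probability $\pi_c/H$, where $\pi_c=\mu_B(c)/\mu_B(\bigcup\cC)$. For a word $z$ of $R'+1$ labels, let $F_c(z)$ be the proportion of heights $0\le h<H-R'$ for which the labels at $(c,h),\ldots,(c,h+R')$ form the word $z$. Put $F=\sum_c\pi_cF_c$. The law in (G4) is within $2R'/H$ of $F$ in $\ell^1$.

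The words read at heights $h$ and $h'$ are independent if $|h-h'|\ge R+R'$. Therefore $F_c(z)$ has variance at most $2(R+R')/(H-R')$, and so does the convex combination $F(z)$. The number of words $z$ does not depend on $n$. By Chebyshev's inequality, the $\ell^1$ distance between $F$ and $\E F$ tends to zero in probability.

Finally, $\E F$ is the average over $0\le h<H-R'$ of the laws of $\zeta_h\ldots\zeta_{h+R'}$ in \eqref{eq:model}, with $x$ conditioned to lie in $\bigcup\cC$. Removing this conditioning gives a model law, and changes $\E F$ by at most $2\delta\le1/(8R')$ in $\ell^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
For every choice of the shifts,
\[
\mu_B(B^*)=H\mu_B(E)\,\mu_B\big({\textstyle\bigcup}\cC\big)\ge\frac R{R+r}(1-\delta)^2\ge1-\frac rR-2\delta\ge1-\eps_m,
\]
which gives (G1). Condition (G2) holds for all large $n$. By Lemmas \ref{lem:matches} and \ref{lem:law}, for large $n$ some choice of the shifts satisfies both (G3) and (G4).
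\end{proof}

\section{The limit of a trimming sequence has minimal self-joinings}\label{sec:msj}

In this section and the next, $S=T_A$ is the limit of a trimming sequence.

\begin{thm}\label{thm:msj}
The automorphism $S$ has minimal self-joinings.
\end{thm}

The proof is at the end of the section. We first transfer (G3) to joinings, and then treat joinings of two coordinates.

\subsection{Joinings produce matches}
Given a test $(\bl;p_1,\ldots,p_k)$, define functions of $\bx=(x_1,\ldots,x_k)\in A^k$ by
\[
G(\bx)=\big(\chi_{p_1}(Sx_1)-\chi_{p_1}(x_1)\big)\prod_{j=2}^k\chi_{p_j}(x_j),\qquad G_m(\bx)=\frac1{L_m}\sum_{t=0}^{L_m-1}G(S_\bl^t\bx).
\]
Let $D_m$ be the set of $\bx\in A^k$ such that $a_m(x_1)$ is near $a_m(x_j)$ for some $j\ge2$.

\begin{lem}\label{lem:joining}
For every test of order $m$ and every $\bl$-joining $\lambda$,
\[
\lambda\big(\{\bx\notin D_m:|G_m(\bx)|>\eta_m\}\big)\le(m+1)\eta_m.
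\]
\end{lem}
\begin{proof}
Write $\ba(\bx)=(a_m(x_1),\ldots,a_m(x_k))$, and let $V$ be the set of $\bx$ for which $\ba(\bx)$ is bad. If all coordinates of $\bx$ are $m$-regular, then $G_m(\bx)=\Delta(\ba(\bx))$. By Fact \ref{fact:limit}(ii) it is therefore enough to prove that $\lambda(V)\le\eta$.

Fix $\bx$. Call $t\ge0$ a \emph{break} if $S^ix_j\in Z_m$ for some $j$ and some $i$ with
\[
\min\{l_jt,l_j(t+1)\}\le i<\max\{l_jt,l_j(t+1)\}.
\]
By Fact \ref{fact:limit}(iii), for each $t$ the set of $\bx$ for which $t$ is a break has $\lambda$-measure at most $2m^2/H$. Cut the set of times into intervals by separating $t$ from $t+1$ at every break $t$. By the same fact, on each such interval $I$ the tuples $\ba(S_\bl^t\bx)$, $t\in I$, form an $\bl$-match.

Put $s=\lceil\beta H\rceil$. We claim that $S_\bl^t\bx\in V$ for fewer than $3m^2Ws$ times $t\in I$. Indeed, on $I$ each coordinate takes each address at most once. So, given $t\in I$, there are at most $k^2(2W+1)\le3m^2W$ times $t'\in I$, including $t$, at which some address is near an address taken at time $t$. From $3m^2Ws$ visits to $V$ we could thus select greedily a spread match of $s$ bad tuples. This contradicts (G3).

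Now count the visits to $V$ during the first $\tau$ times and integrate with respect to $\lambda$. We get
\[
\tau\lambda(V)\le3m^2Ws\,(1+2m^2\tau/H).
\]
Divide by $\tau$ and let $\tau\to\infty$. Since $s\le2\beta H$ by (G2), we obtain $\lambda(V)\le12m^4W\beta=\eta$.
\end{proof}

\begin{lem}\label{lem:dichotomy}
Let $k\ge2$ and let $\lambda$ be an ergodic $\bl$-joining. Then the first coordinate is independent of $(x_2,\ldots,x_k)$, or $\lambda$-almost every $\bx$ belongs to $D_m$ for all sufficiently large $m$.
\end{lem}
\begin{proof}
Suppose first that $\lambda$ is invariant under $S\times\id\times\dots\times\id$. For every $C\subset A^{k-1}$, the measure $Y\mapsto\lambda(Y\times C)$ is then $S$-invariant and bounded by $\nu$. By ergodicity of $S$ it is a multiple of $\nu$. This is the first alternative.

Suppose that $\lambda$ is not invariant under this map. Products of cylinders determine a measure, so there are $p_1,\ldots,p_k\in\bigcup_m\cP_m$ with $\int G\,d\lambda\ne0$. Together with $\bl$ they form a test of order $m$ for all large $m$. By the ergodic theorem, $G_m\to\int G\,d\lambda$ almost everywhere. Hence for almost every $\bx$ we have $|G_m(\bx)|>\eta_m$ for all large $m$. The bounds in Lemma \ref{lem:joining} are summable, so the Borel-Cantelli lemma gives the second alternative.
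\end{proof}

\subsection{Joinings of two coordinates}
\begin{lem}\label{lem:two}
Let $\lambda$ be an ergodic $(l_1,l_2)$-joining different from $\nu\otimes\nu$. Then $l_1=l_2$ and $\lambda$ is off-diagonal.
\end{lem}
\begin{proof}
For $\lambda$-almost every $(x,y)$, the following hold for all large $m$:
\begin{enumerate}[(a)]
\item $a_m(x)$ is near $a_m(y)$;
\item $x$ is $m$-regular;
\item $S^jx\notin Z_m$ whenever $|j|\le W_{m+1}$.
\end{enumerate}
Here (a) comes from Lemma \ref{lem:dichotomy}. Properties (b) and (c) come from the Borel-Cantelli lemma: by Fact \ref{fact:limit} and (G2), each of them fails with probability at most $\eta_m$.

By (a) and (b), for large $m$ there is $d_m$ with $|d_m|\le W_m$ and $a_m(y)=a_m(S^{d_m}x)$. Since $a_{m+1}$ determines $a_m$, we get
\[
a_m(S^{d_{m+1}}x)=a_m(y)=a_m(S^{d_m}x).
\]
By (c) and Fact \ref{fact:limit}(iii), the addresses $a_m(S^jx)$ with $|j|\le W_{m+1}$ are pairwise different. Therefore $d_{m+1}=d_m$, and $d_m$ is eventually equal to some $d=d(x,y)$. The points $y$ and $S^dx$ then lie in the same atom of every $\cP_m$, so $y=S^dx$.

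As $S$ is aperiodic, this equality determines $d$, and $d(S^{l_1}x,S^{l_2}y)=d(x,y)+l_2-l_1$. Poincar\'e recurrence forces $l_1=l_2$. Then $d$ is invariant, hence constant by ergodicity, and $\lambda$ is off-diagonal.
\end{proof}

\subsection{Proof of Theorem \ref{thm:msj}}
\begin{proof}
We use induction on $k$, the case $k=1$ being trivial. Let $k\ge2$ and let $\lambda$ be an ergodic $\bl$-joining. All its marginals are ergodic. In particular, its marginal on the coordinates $2,\ldots,k$ has the required form.

If $x_1$ and $x_j$ are not independent for some $j\ge2$, then Lemma \ref{lem:two} gives $l_1=l_j$ and $x_1=S^dx_j$ almost everywhere for a constant $d$. We add the index $1$ to the class of $j$.

Otherwise $x_1$ is independent of each single $x_j$. By Fact \ref{fact:limit}(i) and (G2),
\[
\lambda(D_m)\le k(2W_m+1)\cdot\frac2{H_m}\le k\eta_m\to0.
\]
This excludes the second alternative of Lemma \ref{lem:dichotomy}. So $x_1$ is independent of $(x_2,\ldots,x_k)$, and the index $1$ forms a class of its own.
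\end{proof}

\section{The limit of a trimming sequence has countable Lebesgue spectrum}\label{sec:spectrum}

\begin{thm}\label{thm:lebesgue}
The automorphism $S$ has countable Lebesgue spectrum.
\end{thm}

We follow the Fej\'er means of spectral measures along the sequence. Given $m\ge0$ and a bounded function $g\colon A_m\to\C$, put $f=g\circ T_{A_m}-g$ and
\[
\Phi_m(g)(\theta)=\frac1{R_{m+1}}\int_{A_m}\Big|\sum_{t=0}^{R_{m+1}-1}f(T_{A_m}^tx)\,e^{-it\theta}\Big|^2d\mu_{A_m}(x).
\]
For $|t|<R_{m+1}$, the integral of $e^{it\theta}\Phi_m(g)(\theta)$ over the circle equals
\begin{equation}\label{eq:fejer}
(1-|t|/R_{m+1})\,\langle f\circ T_{A_m}^t,f\rangle_{L^2(\mu_{A_m})}.
\end{equation}
If $|g|\le1$, then $\|\Phi_m(g)\|_1\le4$ by Parseval's identity.

The multiplicity will come from the shifts themselves. For $m\ge1$ and $\alpha\in\C^m$ define $g_{m,\alpha}$ on $A_m$ as follows. If the label of $x$ at step $m$ is $(\cQ_m(x),u,i)$, then
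\[
g_{m,\alpha}(x)=\sum_{j=1}^m\alpha_je^{2\pi\sqrt{-1}\,ju/r_m}\quad\text{if }i=0,\qquad g_{m,\alpha}(x)=0\quad\text{if }i\ne0.
\]
We write $|\alpha|^2=\sum_j|\alpha_j|^2$ and $\kappa(\theta)=|e^{i\theta}-1|^2$.

\begin{lem}\label{lem:step}
Let $m\ge1$.
\begin{enumerate}[(i)]
\item If $g\colon A_{m-1}\to\C$ is constant on the atoms of $\cQ_m$ and $|g|\le1$, then
\[
\|\Phi_m(g)-\Phi_{m-1}(g)\|_1\le30/r_m.
\]
\item If $\sum_j|\alpha_j|\le1$, then
\[
\big\|\Phi_m(g_{m,\alpha})-|\alpha|^2\kappa/R_m\big\|_1\le11/R_{m+1}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
In both cases the function is bounded by $1$ and is a function $\gamma$ of the label. Let $B=A_{m-1}$ and $U=T_B$, and consider the model \eqref{eq:model}. For $h\ge0$ put
\[
f_t=\gamma(\zeta_{h+t+1})-\gamma(\zeta_{h+t})\quad(0\le t<R'),\qquad \Psi_h(\theta)=\frac1{R'}\,\E\Big|\sum_{t=0}^{R'-1}f_te^{-it\theta}\Big|^2.
\]
For each word of labels, the expression $\frac1{R'}|\sum_tf_te^{-it\theta}|^2$ has $L^1$ norm at most $4$. So by (G4), the function $\Phi_m$ in question is within $1/R'$ in $L^1$ of a convex combination of the $\Psi_h$. It remains to estimate $\Psi_h$ for a fixed $h$.

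(i) Call $b$ \emph{complete} if $[bR,bR+R)\subset[h,h+R')$. Put $f'_t=(g\circ U-g)(y_{h+t})$ if $h+t\in[bR,bR+R)$ for a complete $b$, and $f'_t=0$ otherwise. Then $f'_t=f_t$ unless $h+t$ lies outside these intervals or is the last element of one of them. There are at most $2R+R'/R\le3R'/R$ exceptional $t$. In the $\ell^2$ norm we thus have $\|f-f'\|\le\sqrt{48R'/R}$ and $\|f\|,\|f'\|\le2\sqrt{R'}$. By Parseval's identity and the Cauchy-Schwarz inequality, replacing $f$ by $f'$ changes $\Psi_h$ in $L^1$ by at most $4\sqrt{48/R}\le28/r$.

Write $\sum_tf'_te^{-it\theta}=\sum_bY_b(\theta)$, where $b$ runs over the complete indices and $Y_b$ collects the corresponding $R$ terms. Given $x$, the $Y_b$ are independent. With $\E_v$ denoting expectation over the $v_b$, this gives
\begin{equation}\label{eq:variance}
\E_v\Big|\sum_bY_b\Big|^2=\sum_b\E_v|Y_b|^2+\Big|\sum_b\E_vY_b\Big|^2-\sum_b|\E_vY_b|^2.
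\end{equation}
The average of $f'_t$ over $v_b$ telescopes, so $|\E_vf'_t|\le2/r$. By Parseval's identity, each of the last two terms of \eqref{eq:variance} has $L^1$ norm at most $4R'/r^2$.

Since $U$ preserves $\mu_B$, we have $\E|Y_b|^2=R\,\Phi_{m-1}(g)$. The number $J$ of complete indices satisfies $R'-2R\le JR\le R'$. Altogether, using \eqref{eq:growth},
\[
\|\Psi_h-\Phi_{m-1}(g)\|_1\le\frac{28}r+\frac8{r^2}+\frac{8R}{R'}\le\frac{28}r+\frac{16}{r^2}.
\]
Adding $1/R'$ gives (i).

(ii) Now $\gamma(\zeta_{h+t})=0$ unless $R$ divides $h+t$. The remaining values are independent. They have mean zero and second moment $|\alpha|^2\le1$, because $m<r$. In the sum $\sum_tf_te^{-it\theta}$, the coefficient of $\gamma(\zeta_{h+t})$ has modulus $|e^{i\theta}-1|$ for $0<t<R'$ and modulus $1$ for $t\in\{0,R'\}$. The number of multiples of $R$ strictly between $h$ and $h+R'$ differs from $R'/R$ by at most $2$. Since $\kappa\le4$, we get $|\Psi_h-|\alpha|^2\kappa/R|\le10/R'$ pointwise. Adding $1/R'$ gives (ii).
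\end{proof}

\begin{lem}\label{lem:density}
Let $m\ge1$, and let $g\colon A_m\to\C$ be a function of the address $a_m$. Then the spectral measure of $g\circ S-g$ with respect to $S$ has a density $\Phi(g)$. If $|g|\le1$, then $\|\Phi(g)-\Phi_m(g)\|_1\le60/r_{m+1}$.
\end{lem}
\begin{proof}
We may assume that $|g|\le1$. For $j>m$ the restriction of $g$ to $A_{j-1}$ is constant on the atoms of $\cQ_j$. By Lemma \ref{lem:step}(i), $\Phi_j(g)$ converges in $L^1$ to a function $\Phi(g)$, and its distance from $\Phi_m(g)$ is at most $\sum_{j>m}30/r_j\le60/r_{m+1}$.

Since $A_j$ decreases to $A$, for each $t$ and almost every $x\in A$ we have $T_{A_j}^tx=S^tx$ for all large $j$. By \eqref{eq:fejer} and dominated convergence, the Fourier coefficients of $\Phi_j(g)$ converge to those of the spectral measure of $g\circ S-g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lebesgue}]
The functions $g$ covered by Lemma \ref{lem:density} are dense in $L^2(\nu)$. Since $S$ is ergodic, the corresponding functions $g\circ S-g$ are dense in $L^2_0(\nu)$. The vectors with absolutely continuous spectral measure form a closed subspace, so the spectrum on $L^2_0(\nu)$ is absolutely continuous.

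By the spectral theorem, $L^2_0(\nu)$ is a direct integral over the circle of Hilbert spaces $\mathcal H_\theta$, and the multiplicity at $\theta$ is $\dim\mathcal H_\theta$. Fix $m$ and let $e_1,\ldots,e_m$ be the standard basis of $\C^m$. Let $\Gamma(\theta)$ be the Gram matrix of the components in $\mathcal H_\theta$ of the $m$ functions $g_{m,e_j}\circ S-g_{m,e_j}$. Its quadratic form is $\alpha\mapsto\Phi(g_{m,\alpha})(\theta)$.

Put $M(\theta)=\Gamma(\theta)-(\kappa(\theta)/R_m)I$. If $\sum_j|\alpha_j|\le1$, then by Lemmas \ref{lem:step}(ii) and \ref{lem:density} the quadratic form of $M$ at $\alpha$ has $L^1$ norm at most $71/r_{m+1}$. By polarisation, each entry of $M$ has $L^1$ norm at most $284/r_{m+1}$. By Markov's inequality, outside a set of measure at most $1/m$ the absolute values of the entries of $M(\theta)$ sum to at most
\[
\frac{284m^3}{r_{m+1}}<\frac1{m^2R_m}.
\]
Outside another set of measure at most $1/m$ we have $\kappa(\theta)\ge1/m^2$. Off these two sets $\Gamma(\theta)$ is invertible, so $\dim\mathcal H_\theta\ge m$ on a set of measure at least $1-2/m$. As $m$ is arbitrary, $\dim\mathcal H_\theta=\infty$ almost everywhere.
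\end{proof}

\section{Every Kakutani class of zero entropy contains a prime automorphism}\label{sec:final}

We can now state our main result.

\begin{thm}\label{thm:main}
Let $T$ be an ergodic automorphism of $(X,\mu)$ with zero entropy, and let $\eps>0$. There is a set $A$ with $\mu(A)>1-\eps$ such that $T_A$ has minimal self-joinings and countable Lebesgue spectrum. In particular, $T_A$ is prime, commutes only with its powers, and is mixing of all orders.
\end{thm}
\begin{proof}
We may assume that $\eps<1/2$. Theorem \ref{thm:exist} provides a trimming sequence. By \eqref{eq:tail} and Theorems \ref{thm:msj} and \ref{thm:lebesgue}, its limit $S=T_A$ has the first stated properties. It is mixing, hence prime, and it commutes only with its powers.

For mixing of order $k$, consider off-diagonal measures on $A^k$ given by exponents $d_1,\ldots,d_k$ whose mutual differences tend to infinity. By mixing, any limit point in the compact space of self-joinings has all two-dimensional marginals equal to $\nu\otimes\nu$. Since $\nu\otimes\nu$ is ergodic, the same holds for almost every ergodic component of the limit point. By minimality of self-joinings, these components equal $\nu^{\otimes k}$.
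\end{proof}

Applying the theorem to $T_B$, we see that the sets $A$ for which $T_A$ has these properties are dense in the measure algebra of $(X,\mu)$.

\begin{cor}\label{cor:prime}
For an ergodic automorphism $T$ the following conditions are equivalent:
\begin{enumerate}[(i)]
\item $T$ has zero entropy;
\item $T$ is Kakutani equivalent to a mixing automorphism with minimal self-joinings;
\item $T$ is Kakutani equivalent to a prime automorphism.
\end{enumerate}
\end{cor}
\begin{proof}
Theorem \ref{thm:main} shows that (i) implies (ii), and (ii) implies (iii). If $T$ has positive entropy, then by Abramov's formula so does every automorphism equivalent to it. By Sinai's theorem (see \cite{Glasner}) such an automorphism has a nontrivial Bernoulli factor. This factor has nontrivial proper factors, so (iii) fails.
\end{proof}

The union bound leaves room to run many constructions at the same time.

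\begin{thm}\label{thm:continuum}
Under the assumptions of Theorem \ref{thm:main} there are sets $A_\omega$, indexed by $\omega\in\{0,1\}^\N$, each satisfying its conclusion, such that the automorphisms $T_{A_\omega}$ are pairwise disjoint.
\end{thm}
\begin{proof}
We construct a set $A_w$ for every finite binary word $w$, starting with $X$ for the empty word. At step $m$, for each of the $2^m$ words $w$ of length $m$, we trim the set indexed by the first $m-1$ letters of $w$, using the partition $\cQ_m$ determined by that set. All these trimmings use the same $n$. We regard columns belonging to different words as different, let $\cC$ be the family of all of them, and choose all shifts independently.

We require (G1), (G2), and (G4) for each word, and (G3) for the whole family $\cC$. The proofs in Section \ref{sec:exist} apply with one change: the bound \eqref{eq:count} is multiplied by $2^{m^2}$. This factor does not depend on $n$, so a suitable choice exists for large $n$. The prefixes of each $\omega\in\{0,1\}^\N$ now give a trimming sequence. Let $A_\omega$ be its intersection. The proof of Theorem \ref{thm:main} applies to $A_\omega$.

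Let $\omega\ne\omega'$, and let $\lambda$ be an ergodic joining of $T_{A_\omega}$ and $T_{A_{\omega'}}$. The proofs of Lemmas \ref{lem:joining} and \ref{lem:dichotomy} use only (G3), ergodicity of the automorphism in the first coordinate, and Fact \ref{fact:limit} in each coordinate separately. They therefore apply to $\lambda$, with $\bl=(1,1)$. For large $m$ the two coordinates have their addresses in different columns, so $D_m$ is empty. Hence $\lambda$ is the product measure. By ergodic decomposition, the same is true of every joining.
\end{proof}

The spectra obtained here have infinite multiplicity. We do not know whether every ergodic automorphism of zero entropy also induces one with simple spectrum.

\begin{thebibliography}{99}

\bibitem{AFT}
F.~Abdedou, B.~Fayad, and J.-P. Thouvenot.
\newblock Inducing countable Lebesgue spectrum.
\newblock arXiv:2409.00396, 2024.

\bibitem{Abramov}
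L.~M. Abramov.
\newblock The entropy of a derived automorphism.
\newblock {\em Dokl. Akad. Nauk SSSR}, 128:647--650, 1959.

\bibitem{Conze}
J.-P. Conze.
\newblock \'Equations fonctionnelles et syst\`emes induits en th\'eorie ergodique.
\newblock {\em Z. Wahrscheinlichkeitstheorie verw. Gebiete}, 23:75--82, 1972.

\bibitem{Feldman}
J.~Feldman.
\newblock New $K$-automorphisms and a problem of Kakutani.
\newblock {\em Israel J. Math.}, 24:16--38, 1976.

\bibitem{FO}
N.~A. Friedman and D.~S. Ornstein.
\newblock Ergodic transformations induce mixing transformations.
\newblock {\em Advances in Math.}, 10:147--163, 1973.

\bibitem{Glasner}
E.~Glasner.
\newblock {\em Ergodic theory via joinings}.
\newblock American Mathematical Society, Providence, RI, 2003.

\bibitem{Hoeffding}
W.~Hoeffding.
\newblock Probability inequalities for sums of bounded random variables.
\newblock {\em J. Amer. Statist. Assoc.}, 58:13--30, 1963.

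\bibitem{JRS}
A.~del Junco, M.~Rahe, and L.~Swanson.
\newblock Chacon's automorphism has minimal self-joinings.
\newblock {\em J. Analyse Math.}, 37:276--284, 1980.

\bibitem{JR}
A.~del Junco and D.~J. Rudolph.
\newblock Residual behavior of induced maps.
\newblock {\em Israel J. Math.}, 93:387--398, 1996.

\bibitem{Kakutani}
S.~Kakutani.
\newblock Induced measure preserving transformations.
\newblock {\em Proc. Imp. Acad. Tokyo}, 19:635--641, 1943.

\bibitem{KaLe}
A.~Kanigowski and M.~Lema\'nczyk.
\newblock Spectral theory of dynamical systems.
\newblock arXiv:2006.11616, 2020.

\bibitem{King}
J.~L. King.
\newblock Joining-rank and the structure of finite rank mixing transformations.
\newblock {\em J. Analyse Math.}, 51:182--227, 1988.

\bibitem{KL}
D.~Kwietniak and M.~\L\k{a}cka.
\newblock Feldman-Katok pseudometric and the GIKN construction of royal nonhyperbolic ergodic measures.
\newblock arXiv:1702.01962, first version 2017.

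\bibitem{Ornstein}
D.~S. Ornstein.
\newblock On the root problem in ergodic theory.
\newblock In {\em Proceedings of the Sixth Berkeley Symposium on Mathematical Statistics and Probability, Vol. II}, pages 347--356. Univ. California Press, 1972.

\bibitem{ORW}
D.~S. Ornstein, D.~J. Rudolph, and B.~Weiss.
\newblock Equivalence of measure preserving transformations.
\newblock {\em Mem. Amer. Math. Soc.}, 37(262), 1982.

\bibitem{OS}
D.~S. Ornstein and M.~Smorodinsky.
\newblock Ergodic flows of positive entropy can be time changed to become $K$-flows.
\newblock {\em Israel J. Math.}, 26:75--83, 1977.

\bibitem{Ratner}
M.~Ratner.
\newblock Horocycle flows, joinings and rigidity of products.
\newblock {\em Ann. of Math. (2)}, 118:277--313, 1983.

\bibitem{Rudolph}
D.~J. Rudolph.
\newblock An example of a measure preserving map with minimal self-joinings, and applications.
\newblock {\em J. Analyse Math.}, 35:97--122, 1979.

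\bibitem{Rue}
T.~de la Rue.
\newblock L'ergodicit\'e induit un type spectral maximal \'equivalent \`a la mesure de Lebesgue.
\newblock {\em Ann. Inst. H. Poincar\'e Probab. Statist.}, 34:249--263, 1998.

\bibitem{Shields}
P.~Shields.
\newblock {\em The theory of Bernoulli shifts}.
\newblock University of Chicago Press, 1973.

\end{thebibliography}

\end{document}
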